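\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{assumptionB}{Assumption B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}

\title[The Stokes resolvent estimate with Robin boundary conditions]{The Stokes resolvent estimate on Lipschitz domains\\ with Robin boundary conditions}
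\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $L^p$ resolvent estimates and a bounded $H^\infty$-calculus for Stokes operators with bounded measurable viscosity on every bounded Lipschitz domain in $\R^n$, under no-slip, Navier slip and traction boundary conditions. For $n=3$ the range is $3/2-\eps<p<6$. Hence Taylor's conjecture holds for all these operators, uniformly in the friction at the wall. The proof avoids layer potentials and treats the pressure as a term of lower order.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the estimate
\begin{equation}\label{eq:intro}
|\lambda|\,\|u\|_{L^p(\Omega)}\lesssim \|f\|_{L^p(\Omega)}
\end{equation}
for the Stokes system $\lambda u-\Div(A\nabla u)+\nabla\pi=f$, $\Div u=0$, with solenoidal force $f$, in a bounded Lipschitz domain $\Omega\subseteq\R^n$. It expresses that the Stokes semigroup is analytic on $L^p_\sigma$.

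For $A=\mathrm{Id}$ and the no-slip condition, Taylor~\cite{Tay} conjectured \eqref{eq:intro} for $n=3$ and $3/2-\eps<p<3+\eps$, the range in which the Helmholtz projection is always bounded. For general forces some restriction on $p$ is necessary~\cite{Deu}. Shen~\cite{She} proved the conjecture, and obtained the range $|\frac1p-\frac12|<\frac1{2n}+\eps$ for all $n\ge3$. The $H^\infty$-calculus and maximal regularity in this range, and the planar case, followed in~\cite{KW,Tol18,GT}. Geng and Shen~\cite{GS} reached $p=\infty$ on $C^1$ domains and planar Lipschitz domains. As we recall it, a recent preprint of Shen~\cite{She26} gives \eqref{eq:intro} for $n=3$ and $3/2-\eps<p\le\infty$. We could not consult it, and we claim no novelty for \eqref{eq:intro} in that case.

These works concern constant viscosity and no slip, and Shen's proof of the conjecture rests on layer potentials and Rellich identities for the Stokes system. Much less is known for the two boundary conditions of Robin type,
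\[
\nu\cdot u=0,\quad \bigl((A\nabla u)\nu+\beta u\bigr)_{\tan}=0
\qquad\text{and}\qquad
(A\nabla u)\nu-\pi\nu+bu=0 .
\]
The first is Navier's condition at a wall with friction $\beta$, which ranges from perfect slip at $\beta=0$ to no slip at $\beta=\infty$. The second prescribes the traction at an open boundary. For Navier's condition the $L^p$ theory has been developed on smoother domains~\cite{SS,AEG}. The Hodge conditions treated on Lipschitz domains in~\cite{MM} are different wherever the boundary is curved. For the traction condition there is an $L^2$ theory on Lipschitz domains~\cite{MMW} and an $L^p$ theory on convex domains~\cite{Tol20}. Measurable $A$ were treated on $\R^n$ in~\cite{Tol23}; see~\cite{Haa} for recent developments. To our knowledge, the analogue of Taylor's conjecture has been open for each of the two Robin conditions, and also for measurable $A$ under the no-slip condition.

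Theorem~\ref{thm:main} settles these problems together. It gives \eqref{eq:intro} and a bounded $H^\infty$-calculus for $2\le p<\frac{2n}{n-2}$, and for those dual exponents for which the Helmholtz projection is bounded. For the classical Stokes operator the upper bound improves to $\frac{2n}{n-3}$, and to $\infty$ if $n\le3$. This enlarges the range of~\cite{She} for $n\ge4$ and the range of the functional calculus in~\cite{KW,GT}.

The treatment of the Robin coefficient $b$ is taken from the work of Bechtel and Ros\'en~\cite{BR} on the Kato square root estimate with Robin conditions. They argue directly with the form. Its boundary term commutes with cut-off functions and, being of lower order, gains a positive power of the scale, so that it needs no cancellation. The pressure term shows a similar gain. Let $t\approx|\lambda|^{-1/2}$ and localize the equation to a ball of radius $r=Kt$. Since $u$ and $f$ are orthogonal to gradients, the leading part of the pressure term lives in a boundary layer of thickness $t$. Proposition~\ref{prop:corrector} controls this layer, and the pressure term then gains the factor $K^{-1/2}$. The only Laplace problems involved are scalar and unperturbed.

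Several other ideas are borrowed. Localization at radius $K|\lambda|^{-1/2}$ was used for the Stokes system in~\cite{AGH}, and control of the pressure above the scale $t$ is the key step in~\cite{GS}. Non-local Caccioppoli inequalities for the resolvent appear in~\cite{Tol23}. Our corrector is in the spirit of Kato~\cite{Kat}, and Lemma~\ref{lem:layer} uses the translation argument of Savar\'e~\cite{Sav}. The passage to the functional calculus is a version of the comparison method in~\cite{KW}.

\section{Geometry and function spaces}

Let $n\ge2$ and let $\Omega\subseteq\R^n$ be a bounded, connected Lipschitz domain. Write $\ell=\diam\Omega$, $\nu$ for the outer normal, $\gamma$ for the trace, and
\[
d(y)=\dist(y,\partial\Omega),\quad \Omega(x,r)=\Omega\cap B(x,r),\quad F_\rho=\{y\in\Omega:\dist(y,F)<\rho\}.
\]
The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. Implicit constants may depend on $\Omega$. For $x\in\overline\Omega$ we have
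\begin{equation}\label{eq:measure}
|\Omega(x,r)|\approx r^n\quad(r\le\ell),\qquad |\Omega(x,R)\cap\{d\le s\}|\lesssim sR^{n-1}\quad(R,s>0).
\end{equation}

\begin{assumptionB}
We are given $b\in L^{\tilde q}(\partial\Omega;\C^{n\times n})$ with $\tilde q>n-1$, and one of the following cases holds.
\begin{itemize}
\item[(W)] \emph{Wall.} The friction $\beta\colon\partial\Omega\to[0,\infty]$ is measurable, $Z=H^1(\Omega)$, and
\[
V=\Bigl\{v\in H^1(\Omega)^n:\ \nu\cdot\gamma v=0,\ \int_{\partial\Omega}\beta|\gamma v|^2<\infty\Bigr\}.
\]
\item[(O)] \emph{Open boundary.} Here $\beta=0$, $Z=H^1_0(\Omega)$ and $V=H^1(\Omega)^n$.
\end{itemize}
\end{assumptionB}

We set $\infty\cdot0=0$, so fields in $V$ vanish where $\beta=\infty$. Thus (W) includes no slip and mixed slip/no-slip conditions. The space $V$ is complete for the norm $(\|v\|_{H^1}^2+\int\beta|\gamma v|^2)^{1/2}$ and is stable under multiplication by Lipschitz functions.

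\begin{definition}[Solenoidal fields]
Let $L^p_\sigma$ consist of all $f\in L^p(\Omega)^n$ with $\int_\Omega f\cdot\nabla\zeta=0$ for all $\zeta\in C^\infty(\overline\Omega)$ in case (W), and for all $\zeta\in C_c^\infty(\Omega)$ in case (O). Put $V_\sigma=\{v\in V:\Div v=0\}$. The \emph{Helmholtz projection} $\PP$ is the orthogonal projection onto $L^2_\sigma=(\nabla Z)^\perp$.
\end{definition}

We need some standard facts on $H^{1/4}=H^{1/4}(\Omega)$. This space equals both $[L^2,H^1_0]_{1/4}$ and $[L^2,H^1]_{1/4}$, its dual is $H^{-1/4}(\Omega)$, and extension by zero maps it boundedly into $H^{1/4}(\R^n)$. Moreover, $\PP$ is bounded on $H^{1/4}$, by the regularity theory for the Neumann and Dirichlet Laplacians~\cite{FMM,JK,Sav}. On $L^p$ it can be unbounded, so we use a substitute.

\begin{lemma}[A projection for all exponents]\label{lem:Pi}
There is an operator $\Pi$ which is a bounded projection of $L^p(\Omega)^n$ onto $L^p_\sigma$ for every $p\in(1,\infty)$. Both $\Pi$ and $\Pi^*$ are bounded on $H^{1/4}$. Moreover, $\Pi$ is bounded from $H^1_0$ to $H^1$, and in case \textup{(W)} it preserves $H^1_0$.
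\end{lemma}

\begin{proof}
In case (W), Bogovski\u{\i}'s operator $\mathcal B\colon C_c^\infty(\Omega)\to C_c^\infty(\Omega)^n$ satisfies $\Div\mathcal Bg=g$ when $\int g=0$, and $\|\mathcal Bg\|_{H^{s+1,p}(\R^n)}\lesssim\|g\|_{H^{s,p}(\R^n)}$ for $s\in\R$ and $1<p<\infty$; see~\cite{CM,GHH}. Put $\Pi=1-\mathcal B\Div$ and extend by density. If $f\in L^p_\sigma$, its zero extension is divergence free, so $\Pi f=f$.

In case (O), Rychkov's extension operator $\mathcal E$ is bounded from $H^{s,p}(\Omega)$ to $H^{s,p}(\R^n)$ for all such $s,p$; see~\cite{Ryc}. After a cut-off its values have support in a fixed ball. Put $\Pi f=f-(\nabla\Delta^{-1}\mathcal E\Div f)|_\Omega$, where $\Delta^{-1}$ is the Newtonian potential.
\end{proof}

In particular $V_\sigma$ is dense in $L^2_\sigma$, and $L^2_\sigma\cap L^p$ is dense in $L^p_\sigma$.

\begin{lemma}[Local divergence equation]\label{lem:div}
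There are $0<t_0<\min(1,\ell)$ and $C_0\ge4$ with the following property. Let $x\in\overline\Omega$, $t\le t_0$, and let $g\in L^2(\Omega)$ vanish outside $\Omega(x,4t)$. If $\int g=0$, there is $w\in H^1_0(\Omega)^n$ vanishing outside $\Omega(x,C_0t)$ with
\[
\Div w=g,\qquad \|\nabla w\|_2+t^{-1}\|w\|_2\lesssim\|g\|_2 .
\]
If $x\in\partial\Omega$ and $\int g$ is arbitrary, the same holds with $w\in H^1(\Omega)^n$.
\end{lemma}

\begin{proof}
The set $\Omega(x,4t)$ lies in a subdomain of $\Omega(x,C_0t)$ which is star-shaped with respect to a ball of radius comparable to $t$. Apply Bogovski\u{\i}'s theorem~\cite[Sec.~III.3]{Gal} there. For the last claim, extend $g$ to $B(x,4t)\setminus\Omega$, a set of measure $\approx t^n$, by the constant that makes its integral zero, and solve in $B(x,4t)$.
\end{proof}

The next lemma is a local form of the observation behind~\cite[Sec.~5.3]{BR}.

\begin{lemma}[The boundary term is of lower order]\label{lem:robin}
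There is $\vartheta<1$ such that, for measurable $\Gamma\subseteq\partial\Omega$, $0<t\le1$ and $w\in H^1(\Omega)^n$,
\[
\int_\Gamma|b||\gamma w|^2\lesssim t^{2(1-\vartheta)}\int_{\Gamma_t}\bigl(|\nabla w|^2+t^{-2}|w|^2\bigr).
\]
\end{lemma}

\begin{proof}
Take $\frac12+\frac{n-1}{2\tilde q}<\vartheta<1$. The trace maps $H^\vartheta(\Omega)$ into $L^{2\tilde q'}(\partial\Omega)$. By H\"older's inequality and interpolation,
\[
\int_{\partial\Omega}|b||\gamma w|^2\lesssim\|w\|_2^{2(1-\vartheta)}\|w\|_{H^1}^{2\vartheta}\le t^{2(1-\vartheta)}\bigl(\|w\|_{H^1}^2+t^{-2}\|w\|_2^2\bigr).
\]
Apply this to $(1-\dist(\cdot,\Gamma)/t)_+\,w$.
\end{proof}

\section{Stokes operators with Robin boundary conditions}

Let $A\in L^\infty(\Omega;\mathcal L(\C^{n\times n}))$ and $m\ge0$. Define
\begin{align*}
a_0(u,v)&=\int_\Omega\bigl(A\nabla u\cdot\overline{\nabla v}+m\,u\cdot\overline v\bigr)+\int_{\partial\Omega}b\gamma u\cdot\overline{\gamma v},\\
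a(u,v)&=a_0(u,v)+\int_{\partial\Omega}\beta\,\gamma u\cdot\overline{\gamma v}.
\end{align*}
By Lemma~\ref{lem:robin}, $a_0$ is bounded on $H^1$. We assume that for some $\kappa>0$ and $\omega\in[0,\pi/2)$,
\begin{equation}\label{eq:E}\tag{E}
\Re a_0(v,v)\ge\kappa\|v\|_{H^1}^2,\qquad|\arg a_0(v,v)|\le\omega\qquad(0\ne v\in V).
\end{equation}
The first condition implies the second for some $\omega$.

\begin{example}
Let $A\nabla u=\mu(\nabla u+\nabla u^{\top})$, where the viscosity $\mu$ is measurable and bounded between positive constants. By Korn's inequality and Lemma~\ref{lem:robin}, \eqref{eq:E} holds for large $m$. If $b=0$, it holds for every $m>0$, with $\omega=0$.
\end{example}

\begin{definition}[Stokes operator]
Let $L$ be the operator in $L^2_\sigma$ associated with the form $a$ on $V_\sigma$. The \emph{classical case} is case (W) with $\beta=\infty$, $A=\mathrm{Id}$, $b=0$ and $m=0$.
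\end{definition}

The adjoint $L^*$ is of the same type. Write $S_\theta=\{z\ne0:|\arg z|<\theta\}$ and fix $0<\theta<\pi-\omega$. Given $\lambda\in S_\theta\cup\{0\}$ and $f\in L^2_\sigma$, we always use the notation
\begin{equation}\label{eq:notation}
t=(1+|\lambda|)^{-1/2},\quad u=(\lambda+L)^{-1}f,\quad G=t^{-2}|u|+t^{-1}|\nabla u|+|f|.
\end{equation}
Since $\theta+\omega<\pi$, condition \eqref{eq:E} gives
\begin{equation}\label{eq:coercive}
t^{-2}\|v\|_2^2+\|\nabla v\|_2^2\lesssim\bigl|\lambda\|v\|_2^2+a(v,v)\bigr|\qquad(v\in V).
\end{equation}
Taking $v=u$ yields $\|G\|_2\lesssim\|f\|_2$.

\begin{theorem}[Stokes resolvent estimate and functional calculus]\label{thm:main}
Let $\Omega\subseteq\R^n$ be a bounded Lipschitz domain, and suppose that Assumption~B and \eqref{eq:E} hold. Put $p_+=\frac{2n}{n-2}$, with $p_+=\infty$ if $n=2$. In the classical case put instead $p_+=\frac{2n}{n-3}$, with $p_+=\infty$ if $n\le3$. Suppose either that $2\le p<p_+$, or that $p_+'<p<2$ and $\PP$ is bounded on $L^p$.

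Then, for $0<\theta<\pi-\omega$ and finitely many $\lambda_i\in S_\theta\cup\{0\}$ and $f_i\in L^2_\sigma\cap L^p$,
\begin{equation}\label{eq:R}\tag{R}
\Bigl\|\Bigl(\sum_i(1+|\lambda_i|)^2|(\lambda_i+L)^{-1}f_i|^2\Bigr)^{1/2}\Bigr\|_p\lesssim\Bigl\|\Bigl(\sum_i|f_i|^2\Bigr)^{1/2}\Bigr\|_p .
\end{equation}
Moreover, for $\omega<\phi<\pi$ and every bounded holomorphic $\Phi\colon S_\phi\to\C$,
\begin{equation}\label{eq:H}\tag{H}
\|\Phi(L)f\|_p\lesssim\|\Phi\|_\infty\|f\|_p\qquad(f\in L^2_\sigma\cap L^p).
\end{equation}
The constants depend only on $\Omega$, $p$, the angles, $\|A\|_\infty$, $\tilde q$, $\|b\|_{\tilde q}$, $m$ and $\kappa$. They do not depend on $\beta$.
\end{theorem}

Consequently $e^{-\tau L}$ is a bounded analytic semigroup on $L^p_\sigma$, and it has maximal regularity by~\cite{Wei}.

\begin{remark}[The range of exponents]
The projection $\PP$ is bounded on $L^p$ for $3/2-\eps<p<3+\eps$, and for $4/3-\eps<p<4+\eps$ if $n=2$, where $\eps>0$ depends on $\Omega$; see~\cite{FMM,JK,Mit}. So the theorem covers $3/2-\eps<p<6$ for $n=3$ and $4/3-\eps<p<\infty$ for $n=2$. On convex domains in case (W), $\PP$ is bounded for all $1<p<\infty$ by~\cite{GS10}. Hence the classical Stokes operator on a bounded convex domain in $\R^3$ satisfies \eqref{eq:R} and \eqref{eq:H} for all $1<p<\infty$. We do not claim that $p_+$ is optimal.
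\end{remark}

\begin{remark}[General forces]
For $p_+'<p<p_+$, the estimate $\|\lambda(\lambda+L)^{-1}\PP f\|_p\lesssim\|f\|_p$ holds for all $f\in L^2\cap L^p$ if and only if $\PP$ is bounded on $L^p$. Sufficiency is the theorem. Necessity follows from Fatou's lemma, because $\lambda(\lambda+L)^{-1}\PP f\to\PP f$ in $L^2$ as $\lambda\to+\infty$. For uniformly smooth domains, sufficiency is the result of~\cite{GHHS}.
\end{remark}

\section{A boundary layer property for the Laplacian}

Fix $h\in V$. Put $\psi=\Div h$ and choose $\varphi\in Z$ with $\nabla\varphi=h-\PP h$. Integration by parts gives
\begin{equation}\label{eq:laplace}
\int_\Omega\nabla\varphi\cdot\overline{\nabla\zeta}=-\int_\Omega\psi\overline\zeta\qquad(\zeta\in Z).
\end{equation}
For measurable $F\subseteq\Omega$, write
\[
X(F,\rho)=\int_{F_\rho}\bigl(|\nabla\varphi|^2+\rho^2|\psi|^2\bigr).
\]
In general $\nabla\varphi$ is not in $V$. The goal of this section is to repair this by a change in a thin layer.

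\begin{proposition}[Corrector]\label{prop:corrector}
For $0<t\le t_0$ there is $v\in H^1(\Omega)^n$ with $\Div v=\psi$, and with $\gamma v=0$ in case \textup{(W)}, such that
\[
W=|\nabla v|+t^{-1}|v-\nabla\varphi|+t^{-1}\ind_{\{d\le t\}}|v|
\]
satisfies
\[
\int_{F\cap\{d\ge s\}}W^2\lesssim\frac{X(F,\rho)}{\max(s,t)\,\rho}
\]
for all measurable $F\subseteq\Omega$, $4C_0t\le\rho\le\ell$ and $0\le s\le\rho$.
\end{proposition}

The proof depends on the following substitute for a trace estimate of $\nabla\varphi$.

\begin{lemma}[Boundary layer estimate]\label{lem:layer}
For measurable $F\subseteq\Omega$, $s>0$ and $0<\rho\le\ell$,
\[
\int_{F\cap\{d\le s\}}|\nabla\varphi|^2\lesssim\frac s\rho\,X(F,\rho).
\]
\end{lemma}

\begin{proof}
The claim is trivial unless $s$ is much smaller than $\rho$. In that case, cover $F\cap\{d\le s\}$ with bounded overlap by balls centered on $\partial\Omega$ whose radius is a small multiple of $\rho$. Renaming this radius, it suffices to show
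\begin{equation}\label{eq:layerlocal}
\int_{\Omega(y,\rho)\cap\{d\le s\}}|\nabla\varphi|^2\lesssim\frac s\rho\int_{\Omega\cap B}\bigl(|\nabla\varphi|^2+\rho^2|\psi|^2\bigr),\qquad B=B(y,4\rho),
\end{equation}
where $y\in\partial\Omega$, $s\ll\rho$, and $\Omega$ agrees in $B(y,8\rho)$ with a Lipschitz epigraph $\{z_n>g(z')\}$.

Choose $\tau\approx s$ with $\tau\le\rho/2$ such that the set on the left of \eqref{eq:layerlocal} lies in
\[
\Lambda=\{z\in\Omega(y,\rho):z_n-g(z')<\tau\}.
\]
Take $\xi\in C_c^\infty(B)$ with $0\le\xi\le1$, $\xi=1$ on $B(y,2\rho)$ and $|\nabla\xi|\le1/\rho$. The maps $T_\pm(z)=z\pm\tau\xi(z)e_n$ are diffeomorphisms of $\R^n$. They fix every point outside $B$ and satisfy $|DT_\pm-\mathrm{Id}|\le\tau/\rho$. By \eqref{eq:laplace}, the functional $J(w)=\|\nabla w\|_2^2+2\Re\int\psi\overline w$ obeys
\begin{equation}\label{eq:J}
J(w)-J(\varphi)=\|\nabla(w-\varphi)\|_2^2\qquad(w\in Z).
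\end{equation}
Let $Y$ denote the right-hand side of \eqref{eq:layerlocal}.

In case (W), take $w=\varphi\circ T_+$. We have $T_+(\Omega)\subseteq\Omega\setminus\Lambda$. Integration along vertical segments gives $\|w-\varphi\|_2\lesssim\tau\|\nabla\varphi\|_{L^2(\Omega\cap B)}$, and $w=\varphi$ outside $B$. A change of variables therefore yields
\[
0\le J(w)-J(\varphi)\le-\int_\Lambda|\nabla\varphi|^2+CY .
\]

In case (O), extend $\varphi$ by zero and take $w=\varphi\circ T_-$. Then $w\in H^1_0(\Omega)$ and $w=0$ on $\Lambda$. The same two estimates give $J(w)-J(\varphi)\le CY$, while the right-hand side of \eqref{eq:J} is at least $\int_\Lambda|\nabla\varphi|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corrector}]
We first construct $v$ and then estimate it.

\textbf{Step 1}: construction.

Let $\chi=\min(1,(d/t-1)_+)$. Choose a maximal $t$-separated set $\{y_i\}\subseteq\partial\Omega$ and Lipschitz functions $0\le\zeta_i\le1$ supported in $B(y_i,4t)$, with $|\nabla\zeta_i|\lesssim1/t$ and $\sum\zeta_i=1$ on $\{d\le2t\}$. Put
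\[
g_i=\nabla\bigl(\zeta_i(1-\chi)\bigr)\cdot\nabla\varphi+\zeta_i(1-\chi)\psi .
\]
In case (W), testing \eqref{eq:laplace} with $\zeta_i(1-\chi)$ shows that $\int g_i=0$. In both cases Lemma~\ref{lem:div} provides $w_i$ with $\Div w_i=g_i$. Define
\[
v=\chi\nabla\varphi+\sum_iw_i .
\]
Interior regularity gives $\chi\nabla\varphi\in H^1_0$. As $\sum g_i=-\nabla\chi\cdot\nabla\varphi+(1-\chi)\psi$, we have $\Div v=\psi$. Also $W\lesssim W_1+W_2$, where
\[
W_1=\sum_i\bigl(|\nabla w_i|+t^{-1}|w_i|\bigr)+t^{-1}\ind_{\{d\le2t\}}|\nabla\varphi|,\qquad W_2=\ind_{\{d\ge t\}}|\nabla^2\varphi| .
\]

\textbf{Step 2}: the estimate near the boundary.

The function $W_1$ vanishes where $d>C_0t$, so we may assume $s\le C_0t$. The balls $B(y_i,C_0t)$ have bounded overlap, and those which meet $F$ intersect $\Omega$ inside $F_{\rho/2}$. Lemmas~\ref{lem:div} and~\ref{lem:layer} give
\[
\int_FW_1^2\lesssim t^{-2}\int_{F_{\rho/2}\cap\{d\le2t\}}|\nabla\varphi|^2+\int_{F_{\rho/2}}|\psi|^2\lesssim\frac{X(F,\rho)}{t\rho}.
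\]

\textbf{Step 3}: the estimate in the interior.

If $d(z)\ge\delta$, then
\[
\int_{B(z,\delta/4)}|\nabla^2\varphi|^2\lesssim\int_{B(z,\delta/2)}\bigl(\delta^{-2}|\nabla\varphi|^2+|\psi|^2\bigr).
\]
For $\delta\le\rho$, a covering and Lemma~\ref{lem:layer} yield
\[
\int_{F\cap\{\delta\le d<2\delta\}}|\nabla^2\varphi|^2\lesssim\delta^{-2}\int_{F_{\rho/2}\cap\{d\le3\delta\}}|\nabla\varphi|^2+\int_{F_{\rho/2}}|\psi|^2\lesssim\frac{X(F,\rho)}{\delta\rho}.
\]
The choice $\delta=\rho$ in the interior estimate bounds the integral over $F\cap\{d\ge\rho\}$ by $C\rho^{-2}X(F,\rho)$. Summing over $\delta=2^j\max(s,t)\le\rho$ finishes the proof.
\end{proof}

We also need decay of $\nabla\varphi$ away from the support of $h$.

\begin{lemma}[Decay]\label{lem:decay}
There is $\alpha\in(0,1)$, depending only on $\Omega$, such that if $x\in\Omega$, $h=0$ outside $B(x,2r)$ and $2r\le R\le\ell$, then
\[
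\|\nabla\varphi\|_{L^2(\Omega\setminus B(x,R))}\lesssim(r/R)^{\frac n2-1+\alpha}\|h\|_2 .
\]
\end{lemma}

\begin{proof}
Let $H\in L^2(\Omega)^n$ vanish on $\Omega(x,R)$, and write $H-\PP H=\nabla w$ with $w\in Z$. Then $w$ is harmonic in $\Omega(x,R)$ and satisfies the homogeneous Neumann condition (W) or Dirichlet condition (O) on $\partial\Omega\cap B(x,R)$. De Giorgi's theorem, in Morrey form, gives
\[
\|\nabla w\|_{L^2(\Omega(x,2r))}\lesssim(r/R)^{\frac n2-1+\alpha}\|\nabla w\|_{L^2(\Omega(x,R))}.
\]
Near the boundary this follows from the interior theorem~\cite[Ch.~8]{GiT} after bi-Lipschitz flattening and even or odd reflection. Now use $\langle\nabla\varphi,H\rangle=\langle h,\nabla w\rangle$ and $\|\nabla w\|_2\le\|H\|_2$.
\end{proof}

\section{Reduction to an estimate for local averages}

We reduce Theorem~\ref{thm:main} in three stages to a bound for $L^2$ averages of $G$ at scale $t$. That bound is proved in Section~\ref{sec:average}. We use freely that a bounded operator on $L^p$ is also bounded on $L^p(\ell^2)$.

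\subsection{Reduction to large exponents}

\begin{lemma}[Duality]\label{lem:dual}
Let $1<p<2$ and let $\PP$ be bounded on $L^p$. If \eqref{eq:R} and \eqref{eq:H} hold for $L^*$ with exponent $p'$, then they hold for $L$ with exponent $p$.
\end{lemma}

\begin{proof}
The self-adjoint operator $\PP$ is bounded on $L^{p'}$, and it maps this space into $L^{p'}_\sigma$. For $T$ bounded on $L^2_\sigma$, $f\in L^2_\sigma$ and $g\in L^{p'}$, we have $\langle Tf,g\rangle=\langle f,T^*\PP g\rangle$. Apply this to $\Phi(L)$, and termwise to the resolvents in \eqref{eq:R}.
\end{proof}

\subsection{Reduction to the resolvent}

Let $(Q_j)_{j\ge0}$ be a smooth, self-adjoint, inhomogeneous Littlewood--Paley decomposition on $\R^n$ with $\sum Q_j^2=1$, and put $Q_j=0$ for $j<0$. In compositions with $Q_j$, restriction to $\Omega$ and extension by zero are understood. For $t>0$ put $\Theta_t=t^2L(1+t^2L)^{-2}$.

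\begin{lemma}[Almost orthogonality]\label{lem:ortho}
Let $l,j\ge0$ and $2^{-l-1}<t\le2^{-l}$. Then
\[
\|\Theta_t\Pi Q_j\|_{L^2\to L^2}+\|Q_j\Theta_t\|_{L^2_\sigma\to L^2}\lesssim2^{-|j-l|/4}.
\]
\end{lemma}

\begin{proof}
The second norm equals $\|\Theta_t^*\PP Q_j\|$, and $L^*$ is of the same type as $L$. So it suffices to bound $\Theta_tPQ_j$ for $P\in\{\Pi,\PP\}$. In both cases $P=\Pi P$, and $P,P^*$ are bounded on $H^{1/4}$.

Let $f\in H^1_0$, $w=\Pi f$ and $g\in L^2_\sigma$. Since $\beta=0$ or $\gamma w=0$,
\[
\bigl|\langle w-(1+t^2L)^{-1}w,g\rangle\bigr|=t^2\bigl|a_0\bigl(w,(1+t^2L^*)^{-1}g\bigr)\bigr|\lesssim t\|f\|_{H^1}\|g\|_2 .
\]
Hence $\|\Theta_t\Pi f\|_2\lesssim t\|f\|_{H^1}$, and interpolation gives $\|\Theta_t\Pi f\|_2\lesssim t^{1/4}\|f\|_{H^{1/4}}$. This proves the claim for $j\le l$.

For $j>l$, interpolate $\|\Theta_t^*g\|_2+t\|\Theta_t^*g\|_{H^1}\lesssim\|g\|_2$ to get
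\[
\|Q_jP^*\Theta_t^*g\|_2\lesssim2^{-j/4}\|\Theta_t^*g\|_{H^{1/4}}\lesssim(2^jt)^{-1/4}\|g\|_2 .\qedhere
\]
\end{proof}

\begin{lemma}[Reduction to the resolvent]\label{lem:calculus}
Let $2\le p<p_1<\infty$. If \eqref{eq:R} holds with the exponents $p$ and $p_1$ for all $\theta<\pi-\omega$, then \eqref{eq:H} holds with exponent $p$.
\end{lemma}

\begin{proof}
By the usual approximation we may assume that $\Phi$ has power decay at $0$ and $\infty$. Normalize $\|\Phi\|_\infty=1$. Then
\[
\Phi(L)=60\int_0^\infty T_t\,\frac{dt}t,\qquad T_t=\Phi(L)\Theta_t^3=\Theta_t\bigl(\Phi(L)\Theta_t\bigr)\Theta_t .
\]
By the Cauchy formula, $\Phi(L)\Theta_t$ and $T_t$ are integrals of $\lambda(\lambda+L)^{-1}$ against measures of uniformly bounded variation. Thus $\Phi(L)\Theta_t$ is uniformly bounded on $L^2_\sigma$ and $L^p_\sigma$. By Minkowski's inequality, the family $(T_t)$ inherits the square function bound \eqref{eq:R} in $L^{p_1}_\sigma$. For $t\ge1$, the norm of $\Theta_t$ on $L^p_\sigma$ is $O(t^{-2})$, which disposes of this part of the integral.

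It remains to bound finite sums $\sum_{l\ge0}\widetilde T_l$ on $L^p$, where $\widetilde T_l=T_{2^{-l}\tau}\Pi$, uniformly in $\tau\in(\frac12,1]$. For $j,k\in\mathbb Z$ consider the map
\[
(g_l)_l\mapsto(Q_{l+k}\widetilde T_lQ_{l+j}g_l)_l .
\]
Its norm on $L^{p_1}(\ell^2)$ is $O(1)$. Its norm on $L^2(\ell^2)$ is $O(2^{-(|j|+|k|)/4})$ by Lemma~\ref{lem:ortho}. So its norm on $L^p(\ell^2)$ is $O(2^{-\delta(|j|+|k|)})$ for some $\delta>0$. The Littlewood--Paley inequality now gives
\[
\Bigl|\sum_l\langle\widetilde T_lf,g\rangle\Bigr|\le\sum_{j,k}\Bigl|\sum_l\bigl\langle Q_{l+k}\widetilde T_lQ_{l+j}\,Q_{l+j}f,\ Q_{l+k}g\bigr\rangle\Bigr|\lesssim\|f\|_p\|g\|_{p'} .\qedhere
\]
\end{proof}

\subsection{Reduction to local averages}

With the notation \eqref{eq:notation}, define
\[
U(x)=\Bigl(t^{-n}\int_{\Omega(x,C_0t)}G^2\Bigr)^{1/2}.
\]

\begin{lemma}[Local integrability]\label{lem:local}
Let $2\le q<p_+$. Then $\|u\|_q\lesssim\|f\|_2$, and for $t\le t_0$ and $x\in\Omega$,
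\begin{equation}\label{eq:local}
\|u\|_{L^q(\Omega(x,t))}\lesssim t^{2+n/q}\,U(x).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $q<\frac{2n}{n-2}$. The global bound is Sobolev's inequality. Apply the Gagliardo--Nirenberg inequality to $u$ times a cut-off which equals $1$ on $B(x,2t)$ and is supported in $B(x,4t)$. This gives \eqref{eq:local}, even on $\Omega(x,2t)$.

In the classical case we use the following result~\cite{BS,GK,MW}. There is $\varrho\in(2,\frac{2n}{n-2})$, with $\varrho>\frac{2n}{n-1}$ if $n\ge3$, such that weak solutions $w\in H^1_0$ of $-\Delta w+\nabla\varpi=F$, $\Div w=g$ satisfy
\begin{equation}\label{eq:stationary}
\|\nabla w\|_\varrho\lesssim\|F\|_{W^{-1,\varrho}}+\|g\|_\varrho .
\end{equation}
Since $L^2\subseteq W^{-1,\varrho}$ and $W^{1,\varrho}\subseteq L^q$, the global bound follows.

For the local bound, write $-\Delta u+\nabla\pi=f-\lambda u$, where $\pi$ has mean zero on $\Omega(x,4t)$. Testing with the fields from Lemma~\ref{lem:div} gives $\|\pi\|_{L^2(\Omega(x,4t))}\lesssim t^{1+n/2}U(x)$. Let $\eta$ be a smooth cut-off at scale $t$, equal to $1$ on $B(x,t)$ and supported in $B(x,2t)$. Then $(\eta u,\eta\pi)$ solves the stationary system with
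\[
F=\eta(f-\lambda u)-2(\nabla u)\nabla\eta-u\Delta\eta+\pi\nabla\eta,\qquad g=u\cdot\nabla\eta .
\]
We have $\|F\|_2\lesssim t^{n/2}U(x)$, and $F$ is supported in $B(x,2t)$. The inequalities of Sobolev and H\"older give $\|F\|_{W^{-1,\varrho}}\lesssim t^{1+n/\varrho}U(x)$. The first part of the proof gives the same bound for $\|g\|_\varrho$. By \eqref{eq:stationary},
\[
\|\eta u\|_q\lesssim t^{1+n/q-n/\varrho}\|\nabla(\eta u)\|_\varrho\lesssim t^{2+n/q}U(x).\qedhere
\]
\end{proof}

Given $\lambda_i$ and $f_i$, let $t_i,u_i,U_i$ be the associated quantities.

\begin{lemma}[Reduction to local averages]\label{lem:reduction}
Let $2<p<p_+$. Suppose there is $t_1\in(0,t_0]$ such that, whenever all $t_i\le t_1$,
\begin{equation}\label{eq:A}\tag{A}
\Bigl\|\Bigl(\sum_iU_i^2\Bigr)^{1/2}\Bigr\|_p\lesssim\Bigl\|\Bigl(\sum_i|f_i|^2\Bigr)^{1/2}\Bigr\|_p\qquad(f_i\in L^p_\sigma).
\end{equation}
Then \eqref{eq:R} holds with exponent $p$.
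\end{lemma}

\begin{proof}
For the indices with $t_i>t_1$, Lemma~\ref{lem:local} gives
\[
\Bigl\|\sum_i|t_i^{-2}u_i|^2\Bigr\|_{p/2}\lesssim\sum_i\|u_i\|_p^2\lesssim\sum_i\|f_i\|_2^2\lesssim\Bigl\|\sum_i|f_i|^2\Bigr\|_{p/2}.
\]
For the other indices, pick $q\in(p,p_+)$ and put $\mu=(q/2)'$. Let $M$ be the Hardy--Littlewood maximal operator and let $w\ge0$. By \eqref{eq:measure}, H\"older's inequality and \eqref{eq:local},
\[
\int_\Omega|t_i^{-2}u_i|^2w\lesssim\int_\Omega\Bigl(t_i^{-n}\int_{\Omega(x,t_i)}|t_i^{-2}u_i|^2w\Bigr)dx\lesssim\int_\Omega U_i^2\,M(w^\mu)^{1/\mu}.
\]
Since $\mu<(p/2)'$, the map $w\mapsto M(w^\mu)^{1/\mu}$ is bounded on $L^{(p/2)'}$. Sum over $i$ and apply duality and \eqref{eq:A}.
\end{proof}

\section{The estimate for local averages}\label{sec:average}

We now prove \eqref{eq:A}. It holds for every $p\in[2,\infty)$, with no restriction from $p_+$ or from $\PP$. For $R>0$ and $N\ge1$, define the layer average
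\[
\cM_{R,N}g(x)=\frac N{R^n}\int_{\Omega(x,16R)\cap\{\min(d,R)\le2R/N\}}g .
\]
For $N\le2$ the integral extends over all of $\Omega(x,16R)$.

\begin{proposition}[Non-local Caccioppoli inequality]\label{prop:cacc}
Let $K\ge4C_0$, $t\le t_0$ and $r=Kt\le\ell$. Then $E(x)=r^{-n}\int_{\Omega(x,r)}G^2$ satisfies
\[
E\lesssim\cM_{r,1}(|f|^2)+K^{-1/2}\sum_{k\ge0}2^{-k\alpha}\sum_{j=0}^k\cM_{2^kr,2^j}E\quad\text{on }\Omega,
\]
with a constant independent of $K$.
\end{proposition}

\begin{proof}
Fix $x\in\Omega$. Let $0\le\eta\le1$ be Lipschitz, equal to $1$ on $B(x,r)$ and to $0$ outside $B(x,2r)$, with $|\nabla\eta|\le1/r$. Put $h=\eta^2u\in V$. The functional
\[
\mathcal F(w)=\lambda\langle u,w\rangle+a(u,w)-\langle f,w\rangle\qquad(w\in V)
\]
vanishes on $V_\sigma$. The pressure term is $\mathcal F(h)$.

\textbf{Step 1}: the energy inequality.

The boundary terms and the terms of order zero cancel in $a(\eta u,\eta u)-a(u,h)$. What remains is bounded by
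\[
C\int_{\Omega(x,2r)}\frac{|u|}r\Bigl(|\nabla u|+\frac{|u|}r\Bigr)\lesssim\frac{t^2}K\int_{\Omega(x,2r)}G^2 .
\]
Apply \eqref{eq:coercive} to $\eta u$, divide by $t^2$, and use Young's inequality on $\langle\eta f,\eta u\rangle$. This gives
\begin{equation}\label{eq:energy}
r^nE(x)\lesssim\int_{\Omega(x,2r)}\bigl(|f|^2+K^{-1}G^2\bigr)+t^{-2}|\mathcal F(h)| .
\end{equation}

\textbf{Step 2}: replacing $h$ by the corrector.

Let $\varphi,\psi,v,W$ be as in Proposition~\ref{prop:corrector}. Then $h-v\in V_\sigma$, so $\mathcal F(h)=\mathcal F(v)$. The fields $u$ and $f$ are orthogonal to $\nabla\varphi$, and $\beta=0$ or $\gamma v=0$. Therefore
\begin{equation}\label{eq:pressure}
\mathcal F(h)=\int_\Omega A\nabla u\cdot\overline{\nabla v}+\bigl\langle(\lambda+m)u-f,\ v-\nabla\varphi\bigr\rangle+\int_{\partial\Omega}b\gamma u\cdot\overline{\gamma v}.
\end{equation}
The first two terms are bounded by $Ct\int_\Omega GW$.

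Put $F^0=\Omega(x,8r)$ and $F^k=\Omega(x,2^{k+3}r)\setminus B(x,2^{k+1}r)$ for $k\ge1$. These sets cover $\Omega$. We only keep the non-empty ones, for which $2^kr\le\ell$. Split $F^k$ into
\begin{align*}
F^{k,0}&=F^k\cap\{\min(d,2^kr)\le r\},\\
F^{k,i}&=F^k\cap\{2^{i-1}r<\min(d,2^kr)\le2^ir\}\qquad(1\le i\le k).
\end{align*}
Split $\partial\Omega$ into $\Gamma^0=\{|y-x|<6r\}$ and $\Gamma^k=\{3\cdot2^kr\le|y-x|<6\cdot2^kr\}$ for $k\ge1$. Then $(\Gamma^k)_t\subseteq F^{k,0}\cap\{d\le t\}$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:robin}, the part of the last term of \eqref{eq:pressure} over $\Gamma^k$ is at most $Ct\|G\|_{L^2(F^{k,0})}\|W\|_{L^2(F^{k,0})}$. Altogether,
\begin{equation}\label{eq:sum}
|\mathcal F(h)|\lesssim t\sum_k\sum_{i=0}^k\|G\|_{L^2(F^{k,i})}\|W\|_{L^2(F^{k,i})}.
\end{equation}

\textbf{Step 3}: the estimate on each layer.

If $y\in F^{k,i}$, then $\Omega(y,r)$ lies in the set over which $\cM_{2^kr,2^{k-i}}(\cdot)(x)$ integrates. Fubini's theorem and \eqref{eq:measure} give
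\begin{equation}\label{eq:G}
\|G\|_{L^2(F^{k,i})}^2\lesssim2^ir\,(2^kr)^{n-1}\,\cM_{2^kr,2^{k-i}}E(x).
\end{equation}
In particular $\int_{\Omega(x,2r)}G^2\lesssim r^n\cM_{r,1}E(x)$. Because $\psi=u\cdot\nabla(\eta^2)$, it follows that
\[
\|h\|_2^2+r^2\|\psi\|_2^2\lesssim t^4r^n\cM_{r,1}E(x).
\]
For $k\ge1$, the set $(F^k)_{2^kr}$ does not meet $B(x,2^kr)$, and $\psi$ vanishes on it. Use Lemma~\ref{lem:decay} for these $k$, and $\|\nabla\varphi\|_2\le\|h\|_2$ for $k=0$. We obtain
\[
X(F^k,2^kr)\lesssim2^{-k(n-2+2\alpha)}\,t^4r^n\cM_{r,1}E(x).
\]
Now apply Proposition~\ref{prop:corrector} with $\rho=2^kr$, taking $s=0$ if $i=0$ and $s=2^{i-1}r$ otherwise. In both cases $\max(s,t)\gtrsim2^ir/K$, so
\begin{equation}\label{eq:W}
\|W\|_{L^2(F^{k,i})}^2\lesssim\frac K{2^ir\cdot2^kr}\,2^{-k(n-2+2\alpha)}\,t^4r^n\cM_{r,1}E(x).
\end{equation}

\textbf{Step 4}: conclusion.

Multiply \eqref{eq:G} and \eqref{eq:W}. The thickness $2^ir$ cancels, and $K^{1/2}t/r=K^{-1/2}$. Hence
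\[
t^{-1}\|G\|_{L^2(F^{k,i})}\|W\|_{L^2(F^{k,i})}\lesssim K^{-1/2}r^n2^{-k\alpha}\bigl(\cM_{2^kr,2^{k-i}}E(x)+\cM_{r,1}E(x)\bigr).
\]
Insert this into \eqref{eq:sum} and \eqref{eq:energy}. Since $\sum_k(k+1)2^{-k\alpha}<\infty$, the claim follows with $j=k-i$.
\end{proof}

To absorb the sum we need the norm of the layer averages.

\begin{lemma}[Layer averages]\label{lem:max}
Let $1<P<\infty$ and $N\ge1$. For finitely many $R_i>0$ and $g_i\ge0$,
\[
\Bigl\|\sum_i\cM_{R_i,N}g_i\Bigr\|_P\lesssim N^{1/P}\Bigl\|\sum_ig_i\Bigr\|_P .
\]
\end{lemma}

\begin{proof}
For $w\ge0$, Fubini's theorem gives $\int w\,\cM_{R,N}g\le N\int g\,M_Nw$, where
\[
M_Nw(z)=\sup\Bigl\{R^{-n}\int_{\Omega(z,16R)}w:\ \min(d(z),R)\le2R/N\Bigr\}.
\]
So it suffices to show $\|M_Nw\|_{P'}\lesssim N^{-1/P'}\|w\|_{P'}$. For $N\le2$ this is the maximal theorem.

Let $N>2$, so that the constraint reads $d(z)\le2R/N$. Each $z$ with $M_Nw(z)>\tau$ has an admissible radius $R$ with $\int_{\Omega(z,16R)}w>\tau R^n$. By Vitali's lemma there are disjoint balls $B(z_i,16R_i)$ of this kind such that every ball $B(z,16R)$ of the family meets one with $R\le2R_i$. Then $z\in B(z_i,48R_i)$ and $d(z)\le4R_i/N$. By \eqref{eq:measure},
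\[
|\{M_Nw>\tau\}|\lesssim\sum_i\frac{R_i^n}N\le\frac{\|w\|_1}{N\tau}.
\]
Marcinkiewicz interpolation with the trivial $L^\infty$ bound completes the proof.
\end{proof}

\begin{proposition}[Local averages]\label{prop:average}
For every $p\in[2,\infty)$ there is $t_1\in(0,t_0]$ such that \eqref{eq:A} holds whenever all $t_i\le t_1$.
\end{proposition}

\begin{proof}
Fix a finite $P>\max(1/\alpha,p/2)$, and suppose first that $f_i\in L^{2P}_\sigma$. Apply Proposition~\ref{prop:cacc} to each index, with the same $K$ and $r_i=Kt_i$. By Lemma~\ref{lem:max},
\[
\Bigl\|\sum_iE_i\Bigr\|_P\le C\Bigl\|\sum_i|f_i|^2\Bigr\|_P+CK^{-1/2}\sum_{k\ge0}(k+1)2^{-k(\alpha-1/P)}\Bigl\|\sum_iE_i\Bigr\|_P .
\]
The series converges, and the left-hand side is finite because each $E_i$ is bounded. Fix $K$ so large that the last term can be absorbed, and put $t_1=\min(t_0,\ell/K)$. Since $U_i^2\le K^nE_i$, we obtain \eqref{eq:A} with exponent $2P$. With exponent $2$, it follows from $\|G_i\|_2\lesssim\|f_i\|_2$ and Fubini's theorem.

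To interpolate, let $(g_i)\in L^p(\Omega;\ell^2)$ be arbitrary and take $f_i=\Pi g_i$. Extending by zero, consider the linear map that sends $(g_i)$ to the function
\[
x\mapsto\Bigl(y\mapsto\bigl(t_i^{-2}u_i,\ t_i^{-1}\nabla u_i,\ f_i\bigr)(x+t_iy)\Bigr)_i
\]
on $\Omega$, with values in the Hilbert space $\ell^2(L^2(B(0,C_0)))$. Its norm at $x$ is comparable to $(\sum_iU_i(x)^2)^{1/2}$. By Lemma~\ref{lem:Pi}, this map is bounded for the exponents $2$ and $2P$. By the Riesz--Thorin theorem it is bounded for $p$. As $\Pi$ is the identity on $L^p_\sigma$, this is \eqref{eq:A}.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $p=2$, estimate \eqref{eq:R} follows from $\|G\|_2\lesssim\|f\|_2$. For $2<p<p_+$ it follows from Proposition~\ref{prop:average} and Lemma~\ref{lem:reduction}. Lemma~\ref{lem:calculus}, with any $p_1\in(p,p_+)$, then gives \eqref{eq:H} for $2\le p<p_+$. The same results hold for $L^*$, so Lemma~\ref{lem:dual} covers the exponents below $2$. The friction $\beta$ was used only through its sign in \eqref{eq:coercive}, and hence the constants do not depend on it.
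\end{proof}

\begin{thebibliography}{99}

\bibitem{AGH} K.~Abe, Y.~Giga, M.~Hieber, \emph{Stokes resolvent estimates in spaces of bounded functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{AEG} C.~Amrouche, M.~Escobedo, A.~Ghosh, \emph{Semigroup theory for the Stokes operator with Navier boundary condition on $L^p$ spaces}, in: Waves in Flows, Birkh\"auser, 2021.

\bibitem{BR} S.~Bechtel, A.~Ros\'en, \emph{The Kato square root estimate with Robin boundary conditions}, arXiv:2601.04678.

\bibitem{BS} R.~M.~Brown, Z.~Shen, \emph{Estimates for the Stokes operator in Lipschitz domains}, Indiana Univ. Math. J. 44 (1995).

\bibitem{CM} M.~Costabel, A.~McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010).

\bibitem{Deu} P.~Deuring, \emph{The Stokes resolvent in 3D domains with conical boundary points: nonregularity in $L^p$-spaces}, Adv. Differential Equations 6 (2001).

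\bibitem{FMM} E.~Fabes, O.~Mendez, M.~Mitrea, \emph{Boundary layers on Sobolev--Besov spaces and Poisson's equation for the Laplacian in Lipschitz domains}, J. Funct. Anal. 159 (1998).

\bibitem{GT} F.~Gabel, P.~Tolksdorf, \emph{The Stokes operator in two-dimensional bounded Lipschitz domains}, J. Differential Equations 340 (2022).

\bibitem{Gal} G.~P.~Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem{GHH} M.~Geissert, H.~Heck, M.~Hieber, \emph{On the equation $\Div u=g$ and Bogovski\u{\i}'s operator in Sobolev spaces of negative order}, Oper. Theory Adv. Appl. 168 (2006).

\bibitem{GHHS} M.~Geissert, H.~Heck, M.~Hieber, O.~Sawada, \emph{Weak Neumann implies Stokes}, J. Reine Angew. Math. 669 (2012).

\bibitem{GK} J.~Geng, J.~Kilty, \emph{The $L^p$ regularity problem for the Stokes system on Lipschitz domains}, J. Differential Equations 259 (2015).

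\bibitem{GS10} J.~Geng, Z.~Shen, \emph{The Neumann problem and Helmholtz decomposition in convex domains}, J. Funct. Anal. 259 (2010).

\bibitem{GS} J.~Geng, Z.~Shen, \emph{Resolvent estimates in $L^\infty$ for the Stokes operator in nonsmooth domains}, arXiv preprint (2024).

\bibitem{GiT} D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Haa} L.~Haardt, \emph{$L^p$-extrapolation via non-local decay estimates: theory and applications to the generalized Stokes operator with rough coefficients}, arXiv:2609.10427.

\bibitem{JK} D.~Jerison, C.~E.~Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. 130 (1995).

\bibitem{Kat} T.~Kato, \emph{Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary}, in: Seminar on Nonlinear Partial Differential Equations, Springer, 1984.

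\bibitem{KW} P.~C.~Kunstmann, L.~Weis, \emph{New criteria for the $H^\infty$-calculus and the Stokes operator on bounded Lipschitz domains}, J. Evol. Equ. 17 (2017).

\bibitem{Mit} D.~Mitrea, \emph{Layer potentials and Hodge decompositions in two dimensional Lipschitz domains}, Math. Ann. 322 (2002).

\bibitem{MM} M.~Mitrea, S.~Monniaux, \emph{On the analyticity of the semigroup generated by the Stokes operator with Neumann-type boundary conditions on Lipschitz subdomains of Riemannian manifolds}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{MMW} M.~Mitrea, S.~Monniaux, M.~Wright, \emph{The Stokes operator with Neumann boundary conditions in Lipschitz domains}, J. Math. Sci. 176 (2011).

\bibitem{MW} M.~Mitrea, M.~Wright, \emph{Boundary value problems for the Stokes system in arbitrary Lipschitz domains}, Ast\'erisque 344 (2012).

\bibitem{Ryc} V.~S.~Rychkov, \emph{On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains}, J. London Math. Soc. 60 (1999).

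\bibitem{Sav} G.~Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. 152 (1998).

\bibitem{She} Z.~Shen, \emph{Resolvent estimates in $L^p$ for the Stokes operator in Lipschitz domains}, Arch. Ration. Mech. Anal. 205 (2012).

\bibitem{She26} Z.~Shen, preprint on resolvent estimates for the Stokes operator in three-dimensional Lipschitz domains (2026). Cited from memory and not used in any proof.

\bibitem{SS} Y.~Shibata, R.~Shimada, \emph{On a generalized resolvent estimate for the Stokes system with Robin boundary condition}, J. Math. Soc. Japan 59 (2007).

\bibitem{Tay} M.~E.~Taylor, \emph{Incompressible fluid flows on rough domains}, in: Semigroups of Operators: Theory and Applications, Birkh\"auser, 2000.

\bibitem{Tol18} P.~Tolksdorf, \emph{On the $L^p$-theory of the Navier--Stokes equations on three-dimensional bounded Lipschitz domains}, Math. Ann. 371 (2018).

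\bibitem{Tol20} P.~Tolksdorf, \emph{The Stokes resolvent problem: optimal pressure estimates and remarks on resolvent estimates in convex domains}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{Tol23} P.~Tolksdorf, \emph{A non-local approach to the generalized Stokes operator with bounded measurable coefficients}, Calc. Var. Partial Differential Equations 62 (2023).

\bibitem{Wei} L.~Weis, \emph{Operator-valued Fourier multiplier theorems and maximal $L_p$-regularity}, Math. Ann. 319 (2001).

\end{thebibliography}

\end{document}
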